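\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}

\def\e{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\C{\mathbb C}
\def\G{\mathbb G}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Minimal real-analytic diffeomorphisms of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We carry the approximation by conjugation method over to a non-compact setting and construct minimal real-analytic diffeomorphisms of $\R^d$, and of $\R^d$ with finitely many points removed, for every $d\geq 3$. This answers Ulam's Problem 115 from the Scottish Book in these dimensions. For $d\geq 4$ we also obtain minimal real-analytic flows.
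\end{abstract}

\section{Introduction}

A homeomorphism $f$ of a topological space is called \emph{minimal} if every orbit $\{f^n(x):n\in\Z\}$ is dense, and the same word is used for flows. In Problem 115 of the Scottish Book \cite{Ma}, S. Ulam asked for a homeomorphism of $\R^d$ with a dense orbit, and whether all points but one can have dense orbits. The second question is usually put as follows: do $\R^d$ and $\R^d\setminus\{0\}$ carry minimal homeomorphisms? Orbits have to be two-sided here. By a theorem of W. Gottschalk \cite{Go}, no homeomorphism of a non-compact locally compact metric space has all its forward orbits dense.

Homeomorphisms with a dense orbit were found in 1937 by A. Besicovitch \cite{Be} and J. Oxtoby \cite{Ox}. For minimality the answer in dimension two is negative. The plane is excluded by Brouwer's translation theorem. M. Handel \cite{Ha} excluded the plane with at least two punctures, and P. Le Calvez and J.-C. Yoccoz \cite{LY} proved that the complement of a finite subset of the sphere $S^2$ never has a minimal homeomorphism. J. Franks \cite{Fr} later gave a proof based on the Conley index. In dimension three, L. Hern\'andez-Corbato, P. Le Calvez and F. Ruiz del Portal \cite{HLR} showed that an orientation reversing homeomorphism of $\R^3$ cannot be minimal. To our knowledge, the literature contains no minimal homeomorphism of $\R^d$ or of $\R^d\setminus\{0\}$ for any $d$.

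On compact manifolds a major source of minimal diffeomorphisms is the \emph{approximation by conjugation} method of D. V. Anosov and A. Katok \cite{AK}. A. Fathi and M. Herman \cite{FH} applied it to manifolds with a locally free circle action, and B. Fayad and A. Katok \cite{FK} obtained real-analytic examples on odd spheres. Euclidean space has no locally free circle action, so these theorems do not apply to it.

We share the use of entire approximations with the real-analytic version of the method on the torus due to S. Banerjee \cite{Ba} and developed further by Banerjee and P. Kunde \cite{BK}. There the conjugacies are compositions of shears such as $(x_1,x_2)\mapsto(x_1,x_2+\psi(x_1))$. One first takes for $\psi$ a step function, so that the shear slides whole blocks across the orbits, and then passes to an entire approximation. A shear of this kind commutes with the flow along $x_1$ except at the jumps of $\psi$. We use similar shears inside long flow boxes, and we choose the steps so that all the jumps lie near infinity. In this way orbits can be sent through any given open set while the vector field stays the same on a large ball. We then approximate the conjugated field by an entire one and absorb the error by one more conjugation.

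We prove the following.

\begin{theorem}\label{main}
Let $F$ be a finite, possibly empty, subset of $\R^d$.
\begin{enumerate}
\item If $d\geq 3$, there is a minimal real-analytic diffeomorphism of $\R^d\setminus F$. It is isotopic to the identity and extends to a homeomorphism of $\R^d$ that fixes each point of $F$.
\item If $d\geq 4$, there is a complete real-analytic vector field on $\R^d\setminus F$ whose flow is minimal. For $F=\emptyset$ its components extend to entire functions on $\C^d$.
\end{enumerate}
\end{theorem}

The cases $F=\emptyset$ and $F=\{0\}$ answer the two forms of Ulam's question. For $d=1$, some power of any homeomorphism of $\R\setminus F$ preserves each component and is increasing on it, so no orbit is dense. Together with the theorem of \cite{LY} quoted above, this gives the answer in every dimension.

\begin{corollary}
Let $d\geq1$ and let $F\subset\R^d$ be finite. Then $\R^d\setminus F$ has a minimal homeomorphism if and only if $d\geq 3$.
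\end{corollary}

We do not decide whether $\R^3$ has a minimal flow, and we make no claim that our examples preserve volume.

\section{Preliminaries}\label{prelim}

In this section we fix notation and describe the scheme. We write $\T=\R/\Z$, and ``smooth'' means $C^\infty$. We fix an irrational number $\alpha$ and put $\Sigma:=\R^d\setminus F$.

\subsubsection*{A common setting for flows and diffeomorphisms}

The diffeomorphism will be the period map of a time-periodic vector field. This lets us prove both parts of Theorem \ref{main} at once, by working in one of the following two cases:
\begin{align*}
\text{(C)}\qquad & d\geq 4, && M:=\Sigma, && \G:=\R, && e:=1;\\
\text{(D)}\qquad & d\geq 3, && M:=\Sigma\times\T, && \G:=\Z, && e:=0.
\end{align*}
Thus $e=\dim\G$, and in both cases
\begin{align}\label{dimension}
d-e\geq 3.
\end{align}
We use coordinates $(x,\theta)$ on $M$, with $\theta$ to be ignored in case (C), and we measure distances in the flat metric. In case (D) we identify $\Sigma$ with $\Sigma\times\{0\}$.

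A vector field on $M$ is \emph{admissible} if it is smooth and, in case (D), its $\theta$-component equals $1$. A diffeomorphism of $M$ is \emph{admissible} if it is smooth, is the identity outside a compact set and, in case (D), preserves $\theta$. The flow of a field $X$ is denoted by $\phi^t$. For an admissible field, an orbit starting on $\Sigma$ is on $\Sigma$ exactly at the times $t\in\G$.

\subsubsection*{Entire vector fields}

Let $N:=d+\#F$ and consider the proper real-analytic embedding
\begin{align*}
\iota:\Sigma\to\R^N,\qquad \iota(x):=\big(x,(|x-p|^{-2})_{p\in F}\big).
\end{align*}
For $r>0$ we define two disjoint subsets of $M$:
\begin{align*}
K(r):=\{|\iota(x)|\leq r\},\qquad O(r):=\{|x|>r\}.
\end{align*}
The sets $K(r)$ are compact and exhaust $M$. Fix $r_0\geq2$ larger than $|p|$ for all $p\in F$. For $r\geq r_0$ the set $O(r)\cap\Sigma$ is connected.

Let $\mathcal E$ be the space of entire maps $P:\C^N\times\C\to\C^d$ that are real at real points and $1$-periodic in the last variable. In case (C) we require $P$ to be independent of that variable. Each $P\in\mathcal E$ defines a real-analytic admissible field $[P]$, whose $x$-component is $P(\iota(x),\theta)$. We put
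\begin{align*}
\|P\|_\rho:=\sup\{|P(z,\vartheta)|:\ |z|\leq\rho/8,\ |\mathrm{Im}\,\vartheta|\leq\rho/8\}.
\end{align*}

\subsubsection*{The approximation by conjugation scheme}

A subset of an $m$-dimensional manifold is \emph{thin} if it is covered by countably many smooth images of manifolds of dimension at most $m-2$. We call a complete admissible field $X$ a \emph{dipole field} if it has the following properties.
\begin{enumerate}
\item[(i)] There are two disjoint invariant $2$-tori $A^+$ and $A^-$. The torus $A^\pm$ has a neighbourhood with smooth coordinates $(u,y)\in\T^2\times\{|y|<1\}$, in which $A^\pm=\{y=0\}$ and $X$ is given by $\dot u=(\alpha,1)$, $\dot y=\mp y$.
\item[(ii)] The open sets $U^\pm:=\{m\in M:\ \mathrm{dist}(\phi^t(m),A^\pm)\to0\text{ as }t\to\pm\infty\}$ cover $M$.
\item[(iii)] The sets $\Sigma\setminus U^+$ and $\Sigma\setminus U^-$ are thin in $\Sigma$.
\end{enumerate}
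If $X$ is a dipole field and $h$ is admissible, then $h_*X$ is a dipole field with tori $h(A^\pm)$. The following proposition is proved in section \ref{model}.

\begin{proposition}\label{exists}
Dipole fields exist in both cases.
\end{proposition}

We record three consequences of the definition.
\begin{enumerate}
\item[(a)] The $\omega$-limit set of a point of $U^+$ is all of $A^+$. If $x\in U^+\cap\Sigma$, then $\phi^t(x)$ accumulates at every point of $A^+\cap\Sigma$ as $t\to+\infty$ in $\G$. The same holds for $U^-$ and $A^-$ in negative time.
\item[(b)] There are no zeros and no periodic orbits. Also $A^-\cap U^+=A^+\cap U^-=\emptyset$, and an open set that meets both tori meets every orbit.
\item[(c)] The maps $\phi^t$, $t\geq0$, are equicontinuous on each compact subset of $U^+$. The same holds for $U^-$ in negative time.
\end{enumerate}
Statement (a) holds because the flow on $A^+$ is minimal and, in case (D), a visit near $\Sigma$ takes place near an integer time. Statement (b) follows from (a) and (ii). For (c), a compact subset of $U^+$ enters $\T^2\times\{|y|\leq1/2\}$ in bounded time, and from then on the flow does not increase distances measured in the coordinates $(u,y)$.

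A dipole field $X$ takes the place of the circle action in the usual scheme. Our minimal field will be a limit of conjugates
\begin{align*}
X_n=(H_n)_*X,\qquad H_{n+1}=h_{n+1}\circ H_n,
\end{align*}
by admissible diffeomorphisms. On a large set $K(r_n)$ the field $X_n$ will agree with some $[P_n]$, and the maps $P_n$ will converge on all of $\C^{N+1}$. Each $h_{n+1}$ is a composition of maps of the two kinds constructed in section \ref{conjugacies}.

\section{A general position lemma}

We need arcs that no orbit meets twice. They exist because of (\ref{dimension}).

\begin{lemma}\label{arc}
Let $X$ be a dipole field, let $V\subset\Sigma$ be open in $\Sigma$ and connected, and let $a,b\in V$ lie on different orbits. Then there is a smooth path $c:[0,1]\to V$ from $a$ to $b$ such that
\begin{enumerate}
\item $c'(s)$ and $X(c(s))$ are linearly independent for all $s$;
\item the map $(s,t)\mapsto\phi^t(c(s))$ is injective on $[0,1]\times\R$;
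\item $c(s)\in U^+\cap U^-$ for $0<s<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any smooth path $c_0$ from $a$ to $b$ in $V$ and put
\begin{align*}
c(s):=c_0(s)+s(1-s)(\lambda_0+s\lambda_1),\qquad\lambda=(\lambda_0,\lambda_1)\in\R^{2d}.
\end{align*}
For small $\lambda$ this path lies in $V$. For distinct $s,s'\in(0,1)$, the maps
\begin{align*}
\lambda\mapsto(c(s),c'(s))\qquad\text{and}\qquad\lambda\mapsto(c(s),c(s'))
\end{align*}
are affine isomorphisms of $\R^{2d}$, and their inverses depend smoothly on $s$ and $s'$. We use these inverses to parametrize the bad values of $\lambda$.

Let $E$ be the union of $\Sigma\setminus(U^+\cap U^-)$ with the traces on $\Sigma$ of the orbits of $a$ and $b$. This set is thin. The $\lambda$ for which $c(s)\in E$ for some $s\in(0,1)$ are therefore covered by countably many smooth images of manifolds of dimension at most $1+(d-2)+d$.

The pairs $(x,v)\in\Sigma\times\R^d$ with $v$ a multiple of $X(x)$ form a manifold of dimension $d+e$; in case (D) the condition means $v=0$. So the $\lambda$ that violate statement 1 at some $s\in(0,1)$ lie in a smooth image of a manifold of dimension $1+d+e$.

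The pairs of points of $\Sigma$ on a common orbit form a smooth image of $\Sigma\times\G$. So the $\lambda$ for which $c(s)$ and $c(s')$ lie on a common orbit, for some distinct $s,s'\in(0,1)$, lie in a smooth image of a manifold of dimension $2+d+e$.

By (\ref{dimension}) all three dimensions are less than $2d$, so these sets have measure zero. Since $c'(0)=c_0'(0)+\lambda_0$ and $c'(1)=c_0'(1)-\lambda_0-\lambda_1$, statement 1 also holds at the endpoints for almost every $\lambda$. Choose a small $\lambda$ outside all these null sets. Then statements 1 and 3 hold, and different values of $s\in[0,1]$ give different orbits. As no orbit is periodic, statement 2 follows.
\end{proof}

\section{Construction of the conjugating diffeomorphisms}\label{conjugacies}

We call an open set $T\subset M$ a \emph{bridge} for a dipole field if $T\cap\Sigma$ is connected and meets both tori. We first show that a change of the field inside a bridge can send both tori through any open set. We then show how to restore analyticity without leaving the conjugacy class.

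\subsubsection*{Sliding the tori by shears with step profiles}

\begin{proposition}\label{slide}
Let $T$ be a bridge for a dipole field $X$, and let $B$ be a non-empty open subset of $\Sigma$. Then there is an admissible diffeomorphism $h$ such that $h_*X=X$ outside $T$, both tori of $h_*X$ meet $B$, and $T$ is a bridge for $h_*X$.
\end{proposition}

\begin{proof}
Fix $a\in A^+\cap T\cap\Sigma$. We will find an admissible $h$ such that
\begin{align}\label{half}
h_*X=X\text{ outside }T,\qquad h=\mathrm{Id}\text{ on }A^-\cup\{a\},\qquad h(A^+)\cap B\neq\emptyset.
\end{align}
This is enough. Indeed, $T$ is then a bridge for $h_*X$. The same construction, applied to $h_*X$ in negative time, moves the repelling torus into $B$ and fixes the attracting one.

\vspace{2mm}
\noindent\emph{The arc.} By (iii), $B$ contains a point $b_0\in U^+\cap U^-$. Since $T\cap\Sigma$ meets $A^-$, property (a) gives $\tau\in\G$, $\tau>1$, with $b:=\phi^{-\tau}(b_0)\in T\cap\Sigma$. The points $a\notin U^-$ and $b\in U^-$ lie on different orbits. Let $c$ be a path from $a$ to $b$ in $T\cap\Sigma$ given by Lemma \ref{arc}. Its image $\Gamma$, endpoints included, lies in $U^+$.

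\vspace{2mm}
\noindent\emph{The steps.} Choose $\e>0$ so that the ball of radius $2\e$ about $a$ lies in $T$. By (c) there are $0=s_0<s_1<\dots<s_k=1$ such that the subarcs $\Gamma_j:=c([s_{j-1},s_j])$ satisfy $\mathrm{diam}\,\phi^t(\Gamma_j)<\e$ for all $t\geq0$. By (a) the orbit of $c(s_j)$ comes within $\e$ of $a$ at arbitrarily large times. So we can choose, in this order, times $t_k,t_{k-1},\dots,t_1$ with
\begin{align*}
t_k>\tau,\qquad t_j>t_{j+1}+1\quad(j<k),\qquad\phi^{t_j}(\Gamma_j)\subset T\quad(j\leq k).
\end{align*}
Now take $\delta\in(0,1)$ so small that $\phi^{[0,\delta]}(\Gamma)\subset T$ and $\phi^{[t_j,t_j+\delta]}(\Gamma_j)\subset T$ for all $j$.

\vspace{2mm}
\noindent\emph{The flow box.} Let $S\subset U^+$ be an embedded hypersurface without boundary that is transverse to $X$ and contains $\Gamma$. In case (D) we take a neighbourhood of $\Gamma$ in $\Sigma$. In case (C) we extend $c$ slightly, complete $X,c'$ to a frame along it, and thicken the arc in the $d-2$ new directions. The map $(y,t)\mapsto\phi^t(y)$ is a local diffeomorphism from $S\times\R$ to $M$. By Lemma \ref{arc} it is injective on the compact set $\Gamma\times[-1,t_1+2]$, and hence on a neighbourhood of that set. After shrinking $S$ we may therefore use
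\begin{align*}
(y,t)\in S\times(-1,t_1+2)
\end{align*}
as coordinates on an open subset of $U^+$, and we may assume $\phi^{[0,\delta]}(S)\subset T$. In these coordinates $X=\partial_t$.

\vspace{2mm}
\noindent\emph{The shears.} Let $W_j$ be a smooth compactly supported vector field on $S$ that equals $(s_j-s_{j-1})c'$ along $\Gamma_j$. We take its support so close to $\Gamma_j$ that
\begin{align}\label{jump}
\phi^{[t_j,t_j+\delta]}(\mathrm{supp}\,W_j)\subset T.
\end{align}
Its flow $g_j^s$ satisfies $g_j^1(c(s_{j-1}))=c(s_j)$. Let $\psi_j:\R\to[0,1]$ be a smoothed step function, with compact support in $(0,t_j+\delta)$ and equal to $1$ on $[\delta,t_j]$. Define
\begin{align*}
\sigma_j(y,t):=\big(g_j^{\psi_j(t)}(y),\,t\big),\qquad h:=\sigma_k\circ\dots\circ\sigma_1,
\end{align*}
and extend these maps by the identity outside the flow box. They are admissible, because in case (D) we have $\theta=t\bmod1$.

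Write $h(y,t)=(G_t(y),t)$. Then
\begin{align*}
h_*X=\partial_t+(\partial_tG_t)\circ G_t^{-1}.
\end{align*}
The second term vanishes unless $t$ lies in $[0,\delta]$ or in one of the intervals $[t_j,t_j+\delta]$. The part of the box with $t\in[0,\delta]$ lies in $T$. For $t\in[t_j,t_j+\delta]$ we have $\psi_i(t)=0$ for $i>j$ and $\psi_i(t)=1$ for $i<j$. Hence
\begin{align*}
G_t=g_j^{\psi_j(t)}\circ g_{j-1}^1\circ\dots\circ g_1^1,\qquad(\partial_tG_t)\circ G_t^{-1}=\psi_j'(t)W_j,
\end{align*}
and by (\ref{jump}) this term is supported in $T$. So $h_*X=X$ outside $T$.

The map $h$ fixes $a=(a,0)$, and it fixes $A^-$ pointwise because its support lies in $U^+$. Finally $\psi_j(\tau)=1$ for all $j$, so $h(\phi^\tau(a))=\phi^\tau(b)=b_0\in B$. This proves (\ref{half}).
\end{proof}

\begin{remark}
For the new field, the orbit of $a$ is carried along the whole arc inside $T$. It then follows the old orbit of $b$ through $B$. Later it is brought back in $k$ small steps, each taken during a visit to $T$.
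\end{remark}

\subsubsection*{Passing to an entire vector field}

The next lemma is the classical approximation by Gaussian convolution, used as in H. Whitney's paper \cite{Wh}.

\begin{lemma}\label{gauss}
Let $X$ be an admissible field and let $R,\e>0$. There is $\hat P\in\mathcal E$ such that $[\hat P]$ is $\e$-close to $X$ on $K(R)$ in the $C^1$ norm. If $X=[P]$ on $K(\rho)$ for some $P\in\mathcal E$ and $\rho\geq2$, we can also require $\|\hat P-P\|_\rho<\e$.
\end{lemma}

\begin{proof}
If no $P$ is given, put $P=0$. Write points of $\R^N$ as $v=(x,x')$ with $x\in\R^d$. Let $\chi$ be a smooth function on $\R^N$ that equals $1$ on $\iota(K(R)\cap\Sigma)$ and has compact support in the open set $\{v:\ x\in\Sigma,\ |v-\iota(x)|<1\}$. Put
\begin{align*}
u(v,\theta):=\chi(v)\,(X-[P])(x,\theta)\in\R^d,
\end{align*}
extended by zero. For $\Lambda>0$ define
\begin{align*}
u_\Lambda(z,\vartheta):=\Big(\frac\Lambda\pi\Big)^{\frac{N+1}2}\int_{\R^{N+1}}\exp\Big(-\Lambda\sum_{i=1}^N(z_i-v_i)^2-\Lambda(\vartheta-\theta)^2\Big)\,u(v,\theta)\,dv\,d\theta.
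\end{align*}
Then $u_\Lambda\in\mathcal E$, and $u_\Lambda\to u$ in the $C^1$ norm on $\R^{N+1}$ as $\Lambda\to\infty$. Thus $\hat P:=P+u_\Lambda$ satisfies the first claim for large $\Lambda$.

If $X=[P]$ on $K(\rho)$, then $u$ vanishes for $|v|\leq\rho-1$, and in particular for $|v|\leq\rho/2$. For $|v|\geq\rho/2$, $|z|\leq\rho/8$ and $|\mathrm{Im}\,\vartheta|\leq\rho/8$ we have
\begin{align*}
|\mathrm{Re}\,z-v|^2-|\mathrm{Im}\,z|^2-|\mathrm{Im}\,\vartheta|^2\geq\frac{7\rho^2}{64}.
\end{align*}
Integrating in $\theta$ and $v$ gives $\|u_\Lambda\|_\rho\leq C\Lambda^{N/2}\exp(-7\Lambda\rho^2/64)$ with $C$ independent of $\Lambda$. This tends to zero.
\end{proof}

A small perturbation of a dipole field need not be a dipole field. But on a compact set that contains no whole orbit, every small perturbation is produced by a conjugation. We prove this by J. Moser's path method \cite{Mo}. The solvability of the linearized equation on such sets is a familiar fact (compare \cite[section 6.4]{DH}), and we give an explicit solution.

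\begin{proposition}\label{correct}
Let $r\geq r_0$ and $\e>0$, and let $O(r+2)$ be a bridge for a dipole field $X$. There are an admissible diffeomorphism $h$ and a map $\hat P\in\mathcal E$ such that
\begin{align*}
h_*X=[\hat P]\quad\text{and}\quad|h_*X-X|<\e\qquad\text{on }K(r),
\end{align*}
and $O(r)$ is a bridge for $h_*X$. If $X=[P]$ on $K(\rho)$ for some $P\in\mathcal E$ and $\rho\geq2$, we can also require $\|\hat P-P\|_\rho<\e$.
\end{proposition}

\begin{proof}
By (b), $K(r+2)$ contains no whole orbit. It then contains no backward half-orbit either, since it would contain the $\alpha$-limit set. Let $\beta\geq0$ be a smooth function on $M$ that vanishes on $K(r+1)$ and is positive outside $K(r+2)$. By compactness there is $L>0$ such that, after multiplying $\beta$ by a large constant,
\begin{align}\label{exit}
\int_0^L\beta(\phi^{-t}(m))\,dt>2\qquad\text{for all }m\in K(r+1).
\end{align}

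Fix a smooth function $\chi$ that equals $1$ on $K(r+1)$ and is supported in $K(r+2)$. Take $\hat P$ from Lemma \ref{gauss} with $R=r+2$, and put
\begin{align*}
W:=\chi\cdot([\hat P]-X),\qquad Y_s:=X+sW\quad(0\leq s\leq1).
\end{align*}
We can make $W$ as small as we like in the $C^1$ norm, together with $\|\hat P-P\|_\rho$ if $P$ is given. The fields $Y_s$ are admissible. They are complete because they equal $X$ outside a compact set. Let $\phi_s^t$ be their flows, and put
\begin{align*}
I_s(m,t):=\int_0^t\beta(\phi_s^{-t'}(m))\,dt'.
\end{align*}
If $W$ is small, (\ref{exit}) gives $I_s(m,L)>1$ on $K(r+1)$. Let $\kappa:\R\to[0,1]$ be smooth, with $\kappa(0)=1$ and $\kappa=0$ on $[1,\infty)$. On the interior of $K(r+1)$ define
\begin{align*}
Z_s(m):=\int_0^L\kappa(I_s(m,t))\,\big((\phi_s^t)_*W\big)(m)\,dt.
\end{align*}
On this set $\beta=0$, so we have the two identities
\begin{align*}
Y_sI_s=\beta-\partial_tI_s=-\partial_tI_s,\qquad[Y_s,(\phi_s^t)_*W]=-\partial_t\big((\phi_s^t)_*W\big).
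\end{align*}
They give
\begin{align}\label{homological}
[Y_s,Z_s]=-\int_0^L\partial_t\Big(\kappa(I_s)\,(\phi_s^t)_*W\Big)\,dt=W.
\end{align}
The field $Z_s$ is smooth in $(s,m)$, and in case (D) it has no $\theta$-component. Moreover $|Z_s|\leq C\sup|W|$, where $C$ does not depend on $W$ as long as $W$ is small in the $C^1$ norm.

Multiply $Z_s$ by a fixed smooth function that equals $1$ on $K(r+\frac12)$ and is supported in $K(r+\frac34)$. Let $h_s$ be the isotopy generated by the resulting fields, with $h_0=\mathrm{Id}$, and let $h:=h_1$. This map is admissible. If $W$ is small enough and $h(m)\in K(r)$, then the whole path $h_s(m)$ lies in the interior of $K(r+\frac12)$. At such a point $m$, (\ref{homological}) gives
\begin{align*}
\frac{d}{ds}\,h_s^*Y_s=h_s^*\big(W+[Z_s,Y_s]\big)=0.
\end{align*}
Hence $h_*X=Y_1=[\hat P]$ on $K(r)$, and there $|h_*X-X|=|W|<\e$. Finally, $h$ is the identity on $O(r+2)$, so both tori of $h_*X$ meet the connected set $O(r)\cap\Sigma$.
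\end{proof}

\section{Existence of a limiting vector field}

We now set up the induction. Let $B_1,B_2,\dots$ be non-empty open subsets of $\Sigma$, among which each member of a countable base of $\Sigma$ occurs infinitely often. We say that an admissible field has \emph{property $(n,r)$} if the following two conditions hold.
\begin{enumerate}
\item[(P1)] Each point of $K(n)\cap\Sigma$ is joined to a point of $B_n$ by a forward or backward orbit segment that lies in the interior of $K(r)$.
\item[(P2)] The orbit of each point of $K(n)$ is defined for $|t|\leq1$ and stays in the interior of $K(r)$ for these times.
\end{enumerate}
If $X$ has property $(n,r)$, then so does every admissible field that is uniformly close enough to $X$ on $K(r)$. Indeed, by compactness finitely many times $t\in\G$ suffice in (P1), each of them for a compact set of starting points. Gronwall's inequality, with a Lipschitz constant for $X$, keeps the perturbed segments close to the original ones. In case (D) the perturbed segments still end on $\Sigma$, because the times are integers.

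\begin{proposition}\label{induction}
There are dipole fields $X_n$, maps $P_n\in\mathcal E$, and numbers $\eta_n>0$ and $r_n\geq r_0+n$ such that, for all $n\geq0$:
\begin{enumerate}
\item $X_n=[P_n]$ on $K(r_n)$, and $O(r_n)$ is a bridge for $X_n$;
\item if $n\geq1$, every admissible field $Y$ with $|Y-X_n|<\eta_n$ on $K(r_n)$ has property $(n,r_n)$;
\item $r_{n+1}\geq r_n+1$ and $\|P_{n+1}-P_n\|_{r_n}<2^{-n}$;
\item $|X_{n+1}-X_n|<2^{-n-1}\min(\eta_0,\dots,\eta_n)$ on $K(r_n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with a field given by Proposition \ref{exists}. Apply Proposition \ref{slide} with $T=M$ and $B=O(r_0+2)\cap\Sigma$, and then Proposition \ref{correct} with $r=r_0$. This gives $X_0$ and $P_0$, and we put $\eta_0=1$. Suppose now that stage $n$ has been completed.

\vspace{2mm}
\noindent\emph{Step 1: sending every orbit through $B_{n+1}$.} Apply Proposition \ref{slide} to $X_n$, with the bridge $O(r_n)$ and the set $B_{n+1}$. We obtain a dipole field $X'$ that equals $X_n$ on $K(r_n)$. Both of its tori meet $B_{n+1}$, and $O(r_n)$ is still a bridge. In Steps 2 and 3, the symbols $\phi^t$, $A^\pm$ and $U^\pm$ refer to $X'$.

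\vspace{2mm}
\noindent\emph{Step 2: finding a smaller bridge that can be avoided on the way to $B_{n+1}$.} By Lemma \ref{arc} there is an arc $\Gamma\subset O(r_n)\cap\Sigma$ from a point of $A^+$ to a point of $A^-$ that each orbit meets at one time at most. Every point of $\Gamma$ lies either on one of the tori or in $U^+\cap U^-$. By (a), an orbit that meets $\Gamma$ therefore visits $B_{n+1}$ at arbitrarily large positive times and at arbitrarily large negative times.

Let $x\in K(n+1)\cap\Sigma$. Since $r_n\geq n+2$, we have $x\notin\Gamma$. We claim that an orbit segment disjoint from $\Gamma$ joins $x$ to $B_{n+1}$. If the orbit of $x$ misses $\Gamma$, this follows from (ii) and (a). If it meets $\Gamma$, then one of the two half-orbits of $x$ misses $\Gamma$, and that half-orbit visits $B_{n+1}$ by the previous paragraph.

The time that works for $x$ also works on a compact neighbourhood of $x$ in $\Sigma$. Taking a finite cover, we find a compact set $Q\subset M\setminus\Gamma$ such that each point of $K(n+1)\cap\Sigma$ is joined to $B_{n+1}$ by an orbit segment in $Q$. Let $T$ be the $\delta$-neighbourhood of $\Gamma$, with $\delta$ so small that $\overline T$ is a compact subset of $O(r_n)\setminus Q$. Then $T$ is a bridge for $X'$.

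\vspace{2mm}
\noindent\emph{Step 3: moving the tori farther out.} Choose $r_{n+1}\geq r_n+1$ so that the interior of $K(r_{n+1})$ contains the compact set
\begin{align*}
Q\cup\phi^{[-1,1]}\big(K(n+1)\cup\overline T\big).
\end{align*}
Apply Proposition \ref{slide} to $X'$, with the bridge $T$ and the set $O(r_{n+1}+2)\cap\Sigma$. We obtain a dipole field $X''$ that equals $X'$ outside $T$ and has $O(r_{n+1}+2)$ as a bridge. In particular $X''=X_n=[P_n]$ on $K(r_n)$.

The field $X''$ has property $(n+1,r_{n+1})$. Condition (P1) holds because $X''=X'$ on $Q$. For (P2), follow an orbit of $X''$ from a point of $K(n+1)$, forward or backward, for time at most $1$. After its last visit to $\overline T$, or from the start if there is no such visit, it is an orbit of $X'$. So its endpoint lies in $\phi^{[-1,1]}(K(n+1)\cup\overline T)$.

\vspace{2mm}
\noindent\emph{Step 4: restoring analyticity.} Apply Proposition \ref{correct} to $X''$ with $r=r_{n+1}$, $\rho=r_n$ and $P=P_n$. Call the resulting field $X_{n+1}$ and the resulting map $P_{n+1}$. Statement 1 holds for $n+1$. If $\e$ is small enough, statements 3 and 4 hold for $n$, and $X_{n+1}$ still has property $(n+1,r_{n+1})$. Since this property is stable, we can then choose $\eta_{n+1}$ so that statement 2 holds for $n+1$.
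\end{proof}

By statement 3, the maps $P_n$ converge uniformly on compact subsets of $\C^{N+1}$ to some $P_\infty\in\mathcal E$. We put
\begin{align*}
X_\infty:=[P_\infty].
\end{align*}
This is an admissible real-analytic field, and by statement 1 the fields $X_n$ converge to it uniformly on compact subsets of $M$.

\section{Proof of minimality}

\begin{proposition}\label{minimal}
The field $X_\infty$ is complete. If $\phi^t_\infty$ is its flow, then $\{\phi_\infty^t(x):t\in\G\}$ is dense in $\Sigma$ for every $x\in\Sigma$.
\end{proposition}

\begin{proof}
Let $n\geq1$. By statement 4 of Proposition \ref{induction},
\begin{align*}
|X_\infty-X_n|\leq\sum_{m\geq n}2^{-m-1}\eta_n<\eta_n\qquad\text{on }K(r_n).
\end{align*}
So $X_\infty$ has property $(n,r_n)$ for every $n\geq1$. By (P2) the orbit of every point of $M$ is defined for $|t|\leq1$, and hence for all $t$.

Let $x\in\Sigma$ and let $B\subset\Sigma$ be open and non-empty. There are arbitrarily large $n$ with $B_n\subset B$, and we choose one with $x\in K(n)$. By (P1), $\phi_\infty^t(x)\in B$ for some $t$. This $t$ belongs to $\G$ because $B\subset\Sigma$.
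\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In case (C), Proposition \ref{minimal} says that $X_\infty$ generates a minimal flow. If $F=\emptyset$, then $\iota$ is the identity and $X_\infty$ is entire. This proves part 2.

In case (D), let $f_t(x)$ be the $x$-component of $\phi^t_\infty(x,0)$. The maps $f_t$, $0\leq t\leq1$, form an isotopy of real-analytic diffeomorphisms of $\Sigma$ from the identity to $f:=f_1$. We have $f^n=\phi^n_\infty|_\Sigma$ for all $n\in\Z$, so $f$ is minimal.

It remains to extend $f$ over $F$. Let $p\in F$ and let $S$ be a small sphere about $p$. The set $\phi_\infty^{[-1,1]}(S\times\T)$ is compact in $M$, so it does not contain $(x,0)$ when $x$ is close enough to $p$. For such $x$, the orbit of $(x,0)$ does not reach $S\times\T$ while $|t|\leq1$. Hence $f(x)$ and $f^{-1}(x)$ lie inside $S$. Thus $f$ and $f^{-1}$ extend continuously by $p\mapsto p$, which proves part 1.
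\end{proof}

\section{Construction of a dipole field in every dimension}\label{model}

Here we prove Proposition \ref{exists}. We work first in the lowest dimensions and then add one coordinate at a time.

Put $\omega_1:=\alpha$ and $\omega_2:=(\alpha,1)$. For $k=1,2$, a \emph{$k$-model} on a manifold $V$ is a smooth vector field, not necessarily complete, with the following properties. It has two disjoint invariant $k$-tori $A^\pm$, with neighbourhoods $\T^k\times\{|y|<1\}$ on which it is given by $\dot u=\omega_k$, $\dot y=\mp y$. The set $U^+$ of points whose forward orbit tends to $A^+$ and the set $U^-$ of points whose backward orbit tends to $A^-$ cover $V$. Each of these two sets has thin complement. Note that the neighbourhoods can always be made smaller, by rescaling $y$.

\vspace{2mm}
\noindent\emph{A $1$-model on $\R^3$.} On the unit sphere $S^3\subset\C^2$ let $Y$ generate the flow
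\begin{align*}
(z,w)\mapsto\exp(2\pi i\alpha t)\,\frac{(\exp(t/2)z,\ \exp(-t/2)w)}{|(\exp(t/2)z,\ \exp(-t/2)w)|}.
\end{align*}
On $\{z\neq0\}$, in the coordinates $u=\arg z/2\pi$ and $y=w/z$, it is given by $\dot u=\alpha$, $\dot y=-y$. On $\{w\neq0\}$, in the coordinates $u=\arg w/2\pi$ and $y=z/w$, it is given by $\dot u=\alpha$, $\dot y=y$. So the circle $\gamma^+=\{w=0\}$ is attracting and the circle $\gamma^-=\{z=0\}$ is repelling. Every other orbit runs from $\gamma^-$ to $\gamma^+$ and crosses the torus $\Theta:=\{|z|=|w|\}$ exactly once.

Fix $q\in\Theta$ and restrict $Y$ to $S^3\setminus\{q\}\cong\R^3$. Points with $|z|\geq|w|$ lie in $U^+$ and points with $|z|\leq|w|$ lie in $U^-$. The complement of $U^+$ consists of $\gamma^-$ and the backward orbit of $q$, so it is thin. The same argument applies to $U^-$.

\vspace{2mm}
\noindent\emph{A $2$-model on $\R^4$.} The set $J:=\{\exp(is)q:0<s<\pi\}$ is half of a great circle and lies in $\Theta$. Geodesic polar coordinates at $q$ identify $S^3\setminus\{q,-q\}$ with $S^2\times(0,\pi)$, and $J$ with $\{\text{point}\}\times(0,\pi)$. The Hopf fibration on the first factor gives a principal circle bundle
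\begin{align*}
\Pi:S^3\times(0,\pi)\to S^2\times(0,\pi)=S^3\setminus\{q,-q\}.
\end{align*}
It is trivial over the two open solid tori $\{|z|>|w|\}$ and $\{|z|<|w|\}$. Using a partition of unity, lift $Y$ to a smooth field $\tilde Y$ on the total space. We choose the lift to be $Y+\partial_\xi$ over neighbourhoods of $\gamma^+$ and $\gamma^-$, where $\xi\in\T$ is the fibre coordinate of a trivialization. Then $\tilde Y$ has the required form near the tori $A^\pm:=\Pi^{-1}(\gamma^\pm)$.

Let $\ell=\{\text{point}\}\times(0,\pi)$ be a line in the total space lying over $J$, and restrict $\tilde Y$ to
\begin{align*}
\big(S^3\times(0,\pi)\big)\setminus\ell\cong\R^3\times(0,\pi)\cong\R^4.
\end{align*}
The fibres of $\Pi$ are compact. So an orbit of the restricted field continues until it reaches $\ell$ or its projection reaches $\pm q$, and either event can happen only over $\Theta$. Hence points over $\{|z|\geq|w|\}$ lie in $U^+$ and points over $\{|z|\leq|w|\}$ lie in $U^-$. The complement of $U^+$ is covered by $A^-$, by the preimages of the backward orbits of $\pm q$, and by the backward orbits of the points of $\ell$. Each of these sets is a smooth image of a surface, so the complement is thin. The same argument applies to $U^-$.

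\vspace{2mm}
\noindent\emph{Raising the dimension.} Let $Y$ be a $k$-model on $\R^m$. Take a smooth function $\mu$ on $\R^m$ that equals $1$ near $A^+$ and $-1$ near $A^-$. The system
\begin{align*}
\dot x=Y(x),\qquad\dot s=-\mu(x)s
\end{align*}
is a $k$-model on $\R^{m+1}$, with tori $A^\pm\times\{0\}$ and basins $U^\pm\times\R$. So $\R^d$ has a $1$-model for $d\geq3$ and a $2$-model for $d\geq4$.

\vspace{2mm}
\noindent\emph{Removing $F$.} Choose $\#F$ points of $U^+\cap U^-$ on different orbits. After a diffeomorphism of $\R^d$ we may assume that they form the set $F$. Removing them cuts each of their orbits in two. The later half stays in $U^+$ and the earlier half stays in $U^-$. The complement of each basin grows by finitely many curves and remains thin, since $d\geq3$. So we have a $k$-model $Y$ on $\Sigma$.

\vspace{2mm}
\noindent\emph{Conclusion.} Multiply $Y$ by a positive smooth function that equals $1$ near $A^+\cup A^-$ and makes $Y$ bounded in some complete Riemannian metric on $\Sigma$. The orbits and basins do not change, and the field becomes complete. In case (C), the complete $2$-model is a dipole field. In case (D), let $Y$ be the complete $1$-model. Then $Y+\partial_\theta$ is a dipole field on $\Sigma\times\T$, with tori $A^\pm\times\T$ and basins $U^\pm\times\T$. This proves Proposition \ref{exists} and completes the proof of Theorem \ref{main}.\qed

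\begin{thebibliography}{HLR}

\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem[Ba]{Ba} S. Banerjee, \emph{Non-standard real-analytic realizations of some rotations of the circle}, arXiv:1501.01531.

\bibitem[BK]{BK} S. Banerjee and P. Kunde, \emph{Real-analytic AbC constructions on the torus}, Ergodic Theory Dynam. Systems 39 (2019), 2643--2688.

\bibitem[Be]{Be} A. S. Besicovitch, \emph{A problem on topological transformation of the plane}, Fund. Math. 28 (1937), 61--65.

\bibitem[DH]{DH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier integral operators. II}, Acta Math. 128 (1972), 183--269.

\bibitem[FH]{FH} A. Fathi and M. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque 49 (1977), 37--59.

\bibitem[FK]{FK} B. Fayad and A. Katok, \emph{Analytic uniquely ergodic volume preserving maps on odd spheres}, Comment. Math. Helv. 89 (2014), 963--977.

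\bibitem[Fr]{Fr} J. Franks, \emph{The Conley index and non-existence of minimal homeomorphisms}, Illinois J. Math. 43 (1999), 457--464.

\bibitem[Go]{Go} W. H. Gottschalk, \emph{Orbit-closure decompositions and almost periodic properties}, Bull. Amer. Math. Soc. 50 (1944), 915--919.

\bibitem[Ha]{Ha} M. Handel, \emph{There are no minimal homeomorphisms of the multipunctured plane}, Ergodic Theory Dynam. Systems 12 (1992), 75--83.

\bibitem[HLR]{HLR} L. Hern\'andez-Corbato, P. Le Calvez and F. R. Ruiz del Portal, \emph{About the homological discrete Conley index of isolated invariant acyclic continua}, Geom. Topol. 17 (2013), 2977--3026.

\bibitem[LY]{LY} P. Le Calvez and J.-C. Yoccoz, \emph{Un th\'eor\`eme d'indice pour les hom\'eomorphismes du plan au voisinage d'un point fixe}, Ann. of Math. (2) 146 (1997), 241--293.

\bibitem[Ma]{Ma} R. D. Mauldin (ed.), \emph{The Scottish Book}, second edition, Birkh\"auser, 2015.

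\bibitem[Mo]{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem[Ox]{Ox} J. C. Oxtoby, \emph{Note on transitive transformations}, Proc. Nat. Acad. Sci. U.S.A. 23 (1937), 443--446.

\bibitem[Wh]{Wh} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\end{thebibliography}

\end{document}
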